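\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{a4wide,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\QGr}{QGr}
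\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\title{Stability conditions and helices on noncommutative $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bondal--Polishchuk conjecture, which is true for $\PP^3$, fails for arbitrarily small noncommutative deformations of $\PP^3$, and that their stability manifolds have infinitely many connected components. For the homogenized enveloping algebra of $\sltwo$ we find distinct braid group orbits and distinct components indexed by a free abelian group of infinite rank. They are separated by an action of the tensor category of representations of $\sltwo$. We also treat the four-dimensional Sklyanin algebras.
\end{abstract}

\maketitle

\section{Introduction}

Geometric helices were introduced by Bondal and Polishchuk in \cite{BP}. They axiomatize the sequence of line bundles on a projective space, and the categories they generate include the derived categories of noncommutative projective spaces. Conjecture 2.2 of that paper predicts that any two full exceptional collections in a triangulated category are related by mutations and shifts. A closely related question asks whether Bridgeland's manifold of stability conditions \cite{Br} is connected.

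The conjecture holds for del Pezzo surfaces \cite{KO}. Nordskova and Van den Bergh \cite{NV} proved it for $\PP^3$ and for the other Fano threefolds with a full exceptional collection of length four. In general it is false. The first counterexamples, due to Chang, Haiden and Schroll \cite{CHS}, are Fukaya categories of surfaces. Nordskova \cite{No} then found a smooth projective threefold with infinitely many orbits and a disconnected stability manifold, and her method was extended by Ouchi and Yoshida \cite{OY}. To our knowledge, the case of categories generated by a geometric helix has remained open. It contains the noncommutative minifolds of Loginov and Orlov \cite{LO}, whose Euler matrices in dimension three are classified up to mutation in that paper.

We settle this case in the negative, for both questions, already for deformations of $\PP^3$. The main example is the homogenized enveloping algebra of $\sltwo$. Each irreducible representation of $\sltwo$ gives a spherical object, and the corresponding twists generate a free abelian group of infinite rank. We prove that distinct elements of this group send the Beilinson collection to distinct orbits, and its stability condition to distinct components (Theorem \ref{thm:main}).

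The idea of twisting along orthogonal $3$-spherical objects is taken from \cite{No,OY}. There the twists are detected by a symmetry which acts trivially on the numerical Grothendieck group and permutes the spherical objects. This is not available for $\sltwo$, because our spherical objects have pairwise different classes. We use instead the functors of tensor product with representations of $\sltwo$, which are not invertible. The key step is that compatibility with these functors is an open and closed condition on the stability manifold. Dell, Heng and Licata \cite{DHL} studied the same compatibility for actions of fusion categories. Here there are infinitely many simple objects, and the proof rests on a convexity argument along the Clebsch--Gordan rule. We do not classify all orbits or components, and we make no claim on the connectedness of $\Stab(\PP^3)$ itself.

\medskip

Section \ref{sec:stab} collects what we need on stability conditions, helices and spherical twists, and gives a criterion for separating orbits and components. In Section \ref{sec:quantum} we construct the spherical objects and the tensor action, and prove the key step. Section \ref{sec:examples} contains the main theorem, followed by its analogue for the Sklyanin algebras.

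\section{Stability conditions and exceptional collections}\label{sec:stab}

In this section $\bT$ is the bounded derived category of a finite dimensional $\CC$-algebra of finite global dimension. We write $K(\bT)$ for its Grothendieck group, $\chi$ for the Euler form and $S$ for the Serre functor.

\subsection{Stability conditions}

We denote by $\Stab(\bT)$ the space of stability conditions $\sigma=(Z,\cP)$ with the support property with respect to $K(\bT)$. It is Hausdorff, and $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(K(\bT),\CC)$ \cite{Br,Ba}. For an interval $I$, the category $\cP(I)$ is the extension closure of the $\cP(\phi)$ with $\phi\in I$. Each $\cP((\phi,\phi+1])$ is the heart of a bounded $t$-structure. The largest Harder--Narasimhan (HN) phase of an object $E\neq0$ is denoted by $\phi^+_\sigma(E)$.

We call $\sigma=(Z,\cP)$ and $\tau=(W,\cQ)$ \emph{$\varepsilon$-close} if, for all $\phi\in\RR$,
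\[
\cQ(\phi)\subseteq\cP([\phi-\varepsilon,\phi+\varepsilon]),\qquad
\cP(\phi)\subseteq\cQ([\phi-\varepsilon,\phi+\varepsilon]).
\]
For each $\varepsilon>0$ the stability conditions which are $\varepsilon$-close to $\sigma$ form a neighbourhood of $\sigma$. An autoequivalence $\Phi$ acts on $\Stab(\bT)$ by the homeomorphism $(Z,\cP)\mapsto(Z\circ\Phi^{-1},\Phi\cP)$.

\subsection{Helices}

The mutations of an exceptional pair $(E,F)$ are the pairs $(\mathcal L_EF,E)$ and $(F,\mathcal R_FE)$ given by the triangles
\[
\mathcal L_EF\to\Hom^\bullet(E,F)\otimes E\to F,\qquad
E\to\Hom^\bullet(E,F)^*\otimes F\to\mathcal R_FE.
\]
By the \emph{orbit} of a full exceptional collection we mean the set of collections obtained from it by mutating adjacent objects and shifting single objects, any number of times. Autoequivalences commute with these operations.

\begin{definition}
Extend a full exceptional collection $\cE=(E_0,\dots,E_d)$ to a sequence $(E_i)_{i\in\ZZ}$ by the rule $E_{i-d-1}=S(E_i)[-d]$. This sequence is the \emph{helix} of $\cE$. The helix and the collection are \emph{geometric} if $\Hom^k(E_i,E_j)=0$ for all $i\leq j$ and $k\neq0$.
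\end{definition}

Let $\cF=(F_0,\dots,F_d)$ be a full exceptional collection with $\Hom^{\leq0}(F_i,F_j)=0$ for $i\neq j$. Its extension closure is a heart of finite length, whose simple objects are the $F_i$ \cite[Lemmas 3.14 and 3.16]{Ma}. Giving every $F_i$ the central charge $\sqrt{-1}$ defines a stability condition $\sigma_\cF$, for which $\cP(1/2)$ is this heart.

\begin{proposition}\label{pro:connected}
If $\cE$ is geometric, all the stability conditions $\sigma_\cF$ with $\cF$ in the orbit of $\cE$ belong to one connected component of $\Stab(\bT)$.
\end{proposition}
\begin{proof}
A mutation of a geometric collection is geometric \cite[Theorem 2.3]{BP}. In particular, in every iterated mutation of $\cE$ all morphisms have degree $0$. Under this hypothesis, \cite[Corollary 3.20]{Ma} states that the stability conditions whose heart is the extension closure of some $\cF$ as above form, together with their translates under $\widetilde{GL}{}^+(2,\RR)$, a connected set. They all have the support property, as these hearts have finite length and finitely many simple objects.
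\end{proof}

We denote this component by $\Sigma(\cE)$.

\subsection{Spherical objects}

An object $V$ is \emph{$3$-spherical} if $S(V)\cong V[3]$ and $\Hom^\bullet(V,V)=\CC\oplus\CC[-3]$. The twist $T_V$ is the autoequivalence defined by the triangles
\[
\Hom^\bullet(V,E)\otimes V\to E\to T_V(E).
\]
One has $T_V(V)\cong V[-2]$, and $T_V(E)\cong E$ if $\Hom^\bullet(V,E)=0$. Twists along orthogonal spherical objects commute \cite{ST}.

Let $(V_n)_{n\in I}$ be $3$-spherical objects with $\Hom^\bullet(V_m,V_n)=0$ for $m\neq n$. For $a=(a_n)\in\bigoplus_I\ZZ$ we put $T_a=\prod_nT_{V_n}^{a_n}$.

\begin{lemma}\label{lem:criterion}
Let $\cE$ be geometric, and suppose that for each $\sigma\in\Sigma(\cE)$ the number $\phi^+_\sigma(V_n)$ does not depend on $n$. If the function $n\mapsto a_n-b_n$ is not constant, then the components $T_a\Sigma(\cE)$ and $T_b\Sigma(\cE)$ are distinct, and $T_a\cE$ and $T_b\cE$ lie in distinct orbits.
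\end{lemma}
\begin{proof}
After applying $T_b^{-1}$ we may take $b=0$. Since $T_a^{-1}(V_n)\cong V_n[2a_n]$, we have
\[
\phi^+_{T_a\sigma}(V_n)=\phi^+_\sigma(V_n)+2a_n.
\]
For $\sigma\in\Sigma(\cE)$ the right hand side depends on $n$, so $T_a\sigma\notin\Sigma(\cE)$. The collection $T_a\cE$ is geometric, and $\Sigma(T_a\cE)=T_a\Sigma(\cE)$. If it were in the orbit of $\cE$, this component would be $\Sigma(\cE)$ by Proposition \ref{pro:connected}.
\end{proof}

\section{Quantum projective spaces and representations of $\sltwo$}\label{sec:quantum}

\subsection{Quantum projective spaces}

By a \emph{quantum $\PP^3$} we mean a noetherian Koszul Artin--Schelter regular $\CC$-algebra $A$ of global dimension four, with Hilbert series $(1-s)^{-4}$. Let $\QGr A$ be the category of graded left $A$-modules modulo those which are unions of finite dimensional ones. Let $\qgr A$ be the subcategory given by finitely generated modules, and let $\cO(i)$ be the image of $A(i)$. From now on $\bT=D^b(\qgr A)$. We use the following standard facts.

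\begin{itemize}
\item $\Hom^\bullet(\cO(i),\cO(j))=A_{j-i}\oplus A^*_{i-j-4}[-3]$. For a finitely generated module $M$ and $m\gg0$ one has $\Hom^\bullet(\cO(-m),M)=M_m$ \cite{AZ}.
\item Any four consecutive objects $\cO(i)$ form a full exceptional collection, and their sum is a tilting object \cite{MM}. Hence $\bT$ is a category of the kind considered in Section \ref{sec:stab}, and $K(\bT)\cong K(\PP^3)$ with the same Euler form.
\item $S(M)\cong M^\nu(-4)[3]$, where $\nu$ is the Nakayama automorphism of $A$ \cite[Appendix A]{dNV}.
\end{itemize}
It follows that the Beilinson collection $\cE=(\cO,\cO(1),\cO(2),\cO(3))$ is geometric, with helix $(\cO(i))_{i\in\ZZ}$. We write $\Sigma=\Sigma(\cE)$. This component contains the stability condition $\sigma_0$ attached to
\[
(\cO[3],\ \cO(1)[2],\ \cO(2)[1],\ \cO(3)).
\]

\begin{remark}\label{rmk:central}
A central element $z\in A_k$ defines a natural transformation $M\to M(k)$ on $\bT$. If it is zero on $M$ and invertible on $N$, then naturality gives $\Hom^\bullet(M,N)=\Hom^\bullet(N,M)=0$.
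\end{remark}

\subsection{The homogenized enveloping algebra}

Let $A_\hbar$ be the algebra generated by $e,f,h$ and a central element $t$, all of degree one, with the relations
\[
ef-fe=\hbar\,th,\qquad he-eh=2\hbar\,te,\qquad hf-fh=-2\hbar\,tf.
\]
This is a flat family of quantum $\PP^3$'s \cite{LS}. The algebra $A_0$ is the coordinate ring of $\PP^3$, and rescaling $t$ shows that all the other members are isomorphic. For the rest of this section $A=A_1$. Then $A[t^{-1}]_0$ is the enveloping algebra $U$ of $\sltwo$.

Let $L$ be a finite dimensional representation of $\sltwo$, placed in degree zero, and let $M$ be a graded $A$-module. We make $M\otimes L$ a graded $A$-module by
\[
t(m\otimes l)=tm\otimes l,\qquad x(m\otimes l)=xm\otimes l+tm\otimes xl\quad(x\in\sltwo).
\]
This construction is functorial and exact in both variables. It preserves finite generation and finite dimensionality, and $(M\otimes L)\otimes L'=M\otimes(L\otimes L')$. So the tensor category of representations of $\sltwo$ acts on $\bT$ by exact functors.

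The element $t$ is injective on $A\otimes L$, and its cokernel is the free $A/(t)$-module on $L$. By the graded Nakayama lemma, $A\otimes L$ is free on $1\otimes L$. Therefore
\begin{equation}\label{eq:free}
\cO(i)\otimes L\cong\cO(i)^{\oplus\dim L},\qquad [E\otimes L]=(\dim L)\,[E]\quad\text{in }K(\bT).
\end{equation}

Let $L_n$ be the irreducible representation of dimension $n\geq1$, and put $L_0=0$. Define
\[
V_1=A/(e,f,h)=\CC[t],\qquad V_n=V_1\otimes L_n=L_n[t].
\]
These are simple objects of $\qgr A$, well known as fat points \cite{LS}.

\begin{lemma}\label{lem:spherical}
The objects $V_n$, $n\geq1$, are $3$-spherical and pairwise orthogonal.
\end{lemma}
\begin{proof}
The exact functor $M\mapsto M[t^{-1}]_0$ from $\QGr A$ to $U$-modules has the exact right adjoint $N\mapsto N[t,t^{-1}]$, and $V_n\cong L_n[t,t^{-1}]$ in $\QGr A$. Hence
\[
\Hom^k(V_m,V_n)=\Ext^k_U(L_m,L_n)=H^k(\sltwo,L_m^*\otimes L_n).
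\]
A nontrivial irreducible representation of $\sltwo$ has no cohomology, and the trivial one has cohomology $\CC\oplus\CC[-3]$. It remains to show that $N=S(V_n)[-3]$ is isomorphic to $V_n$.

By the description of $S$, the object $N$ is simple in $\qgr A$, and its graded pieces have dimension $n$ in large degrees. So $t\colon N\to N(1)$ is zero or invertible. It is invertible on $V_n$, and $\Hom^3(V_n,N)\neq0$ by Serre duality. By Remark \ref{rmk:central} it is invertible on $N$ too. Thus $N\cong L[t]$ for an $n$-dimensional representation $L$, which is irreducible because $N$ is simple.
\end{proof}

\subsection{Balanced stability conditions}

\begin{definition}
A stability condition $(Z,\cP)$ on $\bT$ is \emph{balanced} if $\cP(\phi)\otimes L_n\subseteq\cP(\phi)$ for all $\phi$ and $n$.
\end{definition}

To prove that this is an open condition we need to descend subobjects of $E\otimes L_n$ to $E$. We write $E_n=E\otimes L_n$ and fix isomorphisms $L_n\otimes L_2\cong L_{n-1}\oplus L_{n+1}$. They give identifications
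\[
E_n\otimes L_2=E_{n-1}\oplus E_{n+1}\qquad(n\geq1).
\]

\begin{lemma}\label{lem:descent}
Let $\bA\subseteq\bT$ be the heart of a bounded $t$-structure preserved by all the functors $-\otimes L$, and let $E\in\bA$. Suppose that for some $n\geq1$ there are subobjects $F_j\subseteq E_j$ in $\bA$, for $j=n-1,n,n+1$, such that
\begin{equation}\label{eq:CG}
F_n\otimes L_2=F_{n-1}\oplus F_{n+1}
\end{equation}
as subobjects of $E_{n-1}\oplus E_{n+1}$. Then $[F_n]=n[F]$ for a subobject $F\subseteq E$.
\end{lemma}
\begin{proof}
The functors $-\otimes L$ are exact on $\bA$. Assume $n\geq2$. We construct $F_{n-2}\subseteq E_{n-2}$ such that \eqref{eq:CG} holds with $n-1$ in place of $n$.

Let $i\colon L_{n-1}\to L_n\otimes L_2$ and $p\colon L_n\otimes L_2\to L_{n-1}$ be the inclusion and the projection. Let $\mathrm{ev}\colon L_2\otimes L_2\to\CC$ and $\mathrm{coev}\colon\CC\to L_2\otimes L_2$ express the self-duality of $L_2$. The maps
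\begin{align*}
p'&=(\id\otimes\,\mathrm{ev})\circ(i\otimes\id)\colon L_{n-1}\otimes L_2\to L_n,\\
i'&=(p\otimes\id)\circ(\id\otimes\,\mathrm{coev})\colon L_n\to L_{n-1}\otimes L_2
\end{align*}
are adjoint to $i$ and $p$, hence nonzero. By Schur's lemma they are nonzero multiples of the projection to, and the inclusion of, the summand $L_n$.

We use the same letters for these maps tensored with $E$. By \eqref{eq:CG},
\[
i(F_{n-1})\subseteq F_n\otimes L_2,\qquad p(F_n\otimes L_2)\subseteq F_{n-1}.
\]
Tensor both inclusions with $L_2$. Since $\id\otimes\,\mathrm{ev}$ and $\id\otimes\,\mathrm{coev}$ are natural with respect to $F_n\subseteq E_n$, we obtain
\[
p'(F_{n-1}\otimes L_2)\subseteq F_n,\qquad i'(F_n)\subseteq F_{n-1}\otimes L_2.
\]
So the subobject $F_{n-1}\otimes L_2$ of $E_{n-2}\oplus E_n$ projects into $F_n$ and contains $0\oplus F_n$. It is therefore of the form $F_{n-2}\oplus F_n$.

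By descending induction we get subobjects $F_j\subseteq E_j$ for $0\leq j\leq n+1$, with $F_0=0$. By \eqref{eq:free} they satisfy $2[F_j]=[F_{j-1}]+[F_{j+1}]$ for $1\leq j\leq n$. Hence $[F_n]=n[F_1]$, and we take $F=F_1$.
\end{proof}

\begin{proposition}\label{pro:balanced}
The balanced stability conditions form an open and closed subset of $\Stab(\bT)$.
\end{proposition}
\begin{proof}
If $\tau=(W,\cQ)$ is $\varepsilon$-close to a balanced $\sigma=(Z,\cP)$, then for all $\phi$ and $n$
\begin{equation}\label{eq:near}
\cQ(\phi)\otimes L_n\subseteq\cP([\phi-\varepsilon,\phi+\varepsilon])\subseteq\cQ([\phi-2\varepsilon,\phi+2\varepsilon]).
\end{equation}
Letting $\varepsilon$ tend to zero shows that the balanced locus is closed.

Now fix a balanced $\sigma$. Stability conditions with central charge in $\QQ[\sqrt{-1}]$ are dense. By closedness, it is enough to prove that such a $\tau=(W,\cQ)$ is balanced when it is $\frac18$-close to $\sigma$. Let $0\neq E\in\cQ(\phi)$. We must show that $E_n\in\cQ(\phi)$ for all $n$.

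\smallskip
\emph{Step 1: notation.} Choose an integer $c>0$ for which the formula
\[
c\,W(X)\,\overline{W(E)}=\rho(X)+\sqrt{-1}\,\theta(X)
\]
defines homomorphisms $\rho,\theta\colon K(\bT)\to\ZZ$. For $0\neq X\in\cQ(\phi+s)$, the vector $(\rho(X),\theta(X))$ is a positive multiple of $(\cos\pi s,\sin\pi s)$. Consider the hearts
\[
\bA=\cP((\phi-\tfrac12,\phi+\tfrac12]),\qquad \bB=\cQ((\phi,\phi+1]).
\]
The first is preserved by the functors $-\otimes L$. Cutting the $\tau$-HN filtration of $X\in\bA$ at $\phi$ gives a triangle
\[
X^+\to X\to X^-,\qquad X^+\in\cQ((\phi,\phi+1)),\quad X^-\in\cQ((\phi-1,\phi]).
\]
With respect to $\bB$, the only cohomology objects of $X$ are $H^0(X)=X^+$ and $H^1(X)=X^-[1]$.

Put $\mathbf N=\cQ([\phi-\frac14,\phi+\frac14])$. This category is contained in $\bA$, and it contains every $E_n$ by \eqref{eq:near}. If $X\in\mathbf N$ then $X^\pm\in\mathbf N$, so $X^+$ is a subobject of $X$ in $\bA$.

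\smallskip
\emph{Step 2: an extremal property of $X^+$.} Let $X\in\mathbf N$ and let $G\subseteq X$ be a subobject in $\bA$. We claim that
\begin{itemize}
\item[(a)] $\theta(G)\leq\theta(X^+)$;
\item[(b)] if $\theta(G)=\theta(X^+)$, then $\rho(G)\geq\rho(X^+)$, with equality only for $G=X^+$.
\end{itemize}
Let $C=X/G\in\bA$. Taking cohomology gives an exact sequence $0\to G^+\to X^+\to C^+$ in $\bB$. If $J\subseteq C^+$ is the image of the last map, then
\[
\theta(X^+)-\theta(G)=\theta(J)-\theta(G^-).
\]
On $\bB$ the function $\theta$ is nonnegative, and it vanishes exactly on $\cQ(\phi+1)$. As $J$ and $G^-[1]$ lie in $\bB$, this proves (a). If equality holds, then $J\in\cQ(\phi+1)$ and $G^-\in\cQ(\phi)$. All the phases of $C^+$ are less than $\phi+1$, so $J=0$ and $G^+\to X^+$ is an isomorphism. Hence $\rho(G)=\rho(X^+)+\rho(G^-)$, where $\rho(G^-)>0$ unless $G^-=0$. This proves (b).

\smallskip
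\emph{Step 3: convexity.} For $n\geq0$ put $F_n=E_n^+$, $\theta_n=\theta(F_n)$ and $\rho_n=\rho(F_n)$. Since $|\theta|\leq\rho$ on $\mathbf N$,
\begin{equation}\label{eq:growth}
0\leq\theta_n\leq\rho_n\leq\rho(E_n)=n\rho(E).
\end{equation}
Apply Step 2 with
\[
X=E_n\otimes L_2=E_{n-1}\oplus E_{n+1},\qquad X^+=F_{n-1}\oplus F_{n+1},\qquad G=F_n\otimes L_2.
\]
By (a) and \eqref{eq:free} we have $2\theta_n\leq\theta_{n-1}+\theta_{n+1}$. So the integers $\theta_{n+1}-\theta_n$ form a nondecreasing sequence. It is bounded by \eqref{eq:growth}, hence eventually constant.

Thus (b) applies for $n\gg0$, and gives $2\rho_n\geq\rho_{n-1}+\rho_{n+1}$. The integers $\rho_{n+1}-\rho_n$ are then eventually nonincreasing. Since $\rho_n\geq0$ for all $n$, they too are eventually constant. By the equality case of (b), the relation \eqref{eq:CG} holds for all $n\gg0$.

\smallskip
\emph{Step 4: conclusion.} For such an $n$, Lemma \ref{lem:descent} gives a subobject $F\subseteq E$ in $\bA$ with $\theta_n=n\theta(F)$. As $E^+=0$, (a) gives $\theta(F)\leq0$. So the nonnegative convex sequence $(\theta_n)$ vanishes for $n=0$ and for $n\gg0$, and hence for all $n$. It follows that $F_n=0$, that is, $E_n\in\cQ([\phi-\frac14,\phi])$. Finally $\theta(E_n)=n\theta(E)=0$, which forces $E_n\in\cQ(\phi)$.
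\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Homogenized $\sltwo$}

Let $A=A_\hbar$ with $\hbar\neq0$. For $a\in\bigoplus_{n\geq1}\ZZ$ let $T_a$ be the corresponding product of twists along the objects $V_n$ of Lemma \ref{lem:spherical}.

\begin{theorem}\label{thm:main}
As $a$ runs through $\bigoplus_{n\geq1}\ZZ$,
\begin{enumerate}
\item the connected components $T_a\Sigma$ of $\Stab(D^b(\qgr A))$ are pairwise distinct;
\item no two of the geometric collections $T_a(\cO,\cO(1),\cO(2),\cO(3))$ are related by mutations and shifts.
\end{enumerate}
Moreover, $T_a$ acts trivially on the Grothendieck group if and only if $\sum_n n^2a_n=0$. Hence infinitely many orbits contain a collection with the same classes as the Beilinson collection, and each central charge occurring in $\Sigma$ occurs in infinitely many components.
\end{theorem}
\begin{proof}
By \eqref{eq:free}, the functors $-\otimes L$ preserve the extension closure of $\cO[3],\cO(1)[2],\cO(2)[1],\cO(3)$. The $\sigma_0$-semistable objects are the shifts of the objects of this heart, so $\sigma_0$ is balanced. By Proposition \ref{pro:balanced}, every $\sigma\in\Sigma$ is balanced.

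For such a $\sigma$, tensor the HN filtration of $V_1$ with $L_n$. The factors remain semistable of the same phases, and they are nonzero by \eqref{eq:free}. We obtain the HN filtration of $V_n=V_1\otimes L_n$, so $\phi^+_\sigma(V_n)=\phi^+_\sigma(V_1)$. A finitely supported sequence is constant only if it is zero. Thus (1) and (2) follow from Lemma \ref{lem:criterion}.

Let $\rk\colon K(\bT)\to\ZZ$ send each $[\cO(i)]$ to $1$. We have $[V_n]=n[V_1]$ and $\chi(V_1,\cO(i))=-\chi(\cO(i),V_1)=-1$. In particular $\rk(V_1)=-\chi(V_1,V_1)=0$. The twist along $V_n$ sends $v$ to $v-\chi(V_n,v)[V_n]$, and therefore
\[
T_a(v)=v+\Big(\sum_n n^2a_n\Big)\rk(v)\,[V_1].
\]
This gives the remaining assertions.
\end{proof}

\begin{remark}
The simplest numerically trivial example is $T_{V_1}^4T_{V_2}^{-1}$. Note also that the exceptional object $T_{V_n}(\cO)$ is the cone of a map $V_n^{\oplus n}[-3]\to\cO$. It belongs to a full exceptional collection, but it is not a shift of an object of $\qgr A$. On $\PP^3$ every full exceptional collection consists of shifted vector bundles \cite{NV}.
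\end{remark}

\subsection{Sklyanin algebras}

Let $\alpha_1,\alpha_2,\alpha_3\in\CC\setminus\{0,\pm1\}$ satisfy $\alpha_1+\alpha_2+\alpha_3+\alpha_1\alpha_2\alpha_3=0$. The Sklyanin algebra $A$ has generators $x_0,\dots,x_3$ and relations
\begin{equation}\label{eq:sklyanin}
x_0x_i-x_ix_0=\alpha_i(x_jx_k+x_kx_j),\qquad x_0x_i+x_ix_0=x_jx_k-x_kx_j,
\end{equation}
where $(i,j,k)$ runs through the cyclic permutations of $(1,2,3)$. By \cite{SS} it is a quantum $\PP^3$, and the element
\[
\Omega=x_1^2+\frac{1+\alpha_1}{1-\alpha_2}\,x_2^2+\frac{1-\alpha_1}{1+\alpha_3}\,x_3^2
\]
is central. The algebra is Calabi--Yau \cite{BSW}, so $S(M)\cong M(-4)[3]$. Consider the point modules
\[
P_0=A/(x_1,x_2,x_3)=\CC[x_0],\qquad P_1=A/(x_0,x_2,x_3)=\CC[x_1].
\]
Choose $b,c$ with $b^2=\alpha_2$ and $c^2=\alpha_3$. The substitution
\[
x_0\mapsto bc\,x_1,\qquad x_1\mapsto-\sqrt{-1}\,x_0,\qquad x_2\mapsto-\sqrt{-1}\,b\,x_3,\qquad x_3\mapsto-c\,x_2
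\]
belongs to the familiar Heisenberg symmetry of $A$: it permutes the six relations up to scalars. It induces an autoequivalence $\gamma$ of $\bT$ which fixes each $\cO(i)$ and exchanges $P_0$ and $P_1$.

\begin{lemma}
The objects $P_0$ and $P_1$ are $3$-spherical and orthogonal.
\end{lemma}
\begin{proof}
The element $\Omega$ is zero on $P_0$ and invertible on $P_1$, so they are orthogonal by Remark \ref{rmk:central}. Using $\gamma$, it is enough to consider $P_0$. We have $\Hom(P_0,P_0)=\CC$ and $P_0(1)\cong P_0$, so $S(P_0)\cong P_0[3]$. By Serre duality we only need $\Ext^1(P_0,P_0)=0$.

Take the tilting object $\bigoplus_{r=0}^3\cO(-m-r)$ with $m\gg0$. Its endomorphism algebra is given by a quiver with four vertices and the relations \eqref{eq:sklyanin}. The object $P_0$ corresponds to the representation of dimension $(1,1,1,1)$ in which $x_0$ acts by $1$ and the other generators by $0$. A self-extension is a deformation over $\CC[\epsilon]/(\epsilon^2)$. After rescaling the bases, $x_0$ still acts by $1$, while $x_i$ acts from vertex $r$ to vertex $r+1$ by some $\epsilon u_{r,i}$. The relations say that $u_{r,i}-u_{r+1,i}=0$ and $u_{r,i}+u_{r+1,i}=0$ for $r=0,1$. Hence the deformation is trivial.
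\end{proof}

Here an invertible symmetry is available, and the argument of \cite{No,OY} takes the place of Proposition \ref{pro:balanced}.

\begin{theorem}
Let $A$ be a Sklyanin algebra and put $\Phi=T_{P_0}T_{P_1}^{-1}$. Then $\Phi$ acts trivially on the Grothendieck group. The components $\Phi^k\Sigma$, $k\in\ZZ$, are pairwise distinct, and no two of the collections $\Phi^k(\cO,\cO(1),\cO(2),\cO(3))$ are related by mutations and shifts.
\end{theorem}
\begin{proof}
The functor $\gamma$ acts trivially on $K(\bT)$. Hence $[P_0]=[P_1]$, which gives the first assertion. The fixed locus of $\gamma$ in $\Stab(\bT)$ is closed. It is also open, since $\gamma$ preserves central charges and $\sigma\mapsto Z$ is a local homeomorphism. It contains $\sigma_0$, and so it contains $\Sigma$. Thus $\phi^+_\sigma(P_0)=\phi^+_\sigma(P_1)$ for all $\sigma\in\Sigma$, and Lemma \ref{lem:criterion} applies.
\end{proof}

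\end{document}
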